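\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fC}{\mathfrak C}
\newcommand{\bt}{\mathbf t}
\newcommand{\br}{\mathbf r}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\IX}{\overline{I}X}
\newcommand{\IZ}{\overline{I}Z}
\newcommand{\wl}{\omega_{\log}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\tw}{\mathrm{tw}}
\DeclareMathOperator{\LGQ}{LGQ}
\DeclareMathOperator{\LGQG}{LGQG}
\DeclareMathOperator{\ev}{ev}
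\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Crit}{Crit}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{observation}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\title{Gauged linear sigma models and the all-chamber mirror theorem in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A gauged linear sigma model gives one curve-counting theory for each GIT chamber and each value of a stability parameter $\epsilon$. For the toroidal orbifold $[E^3/\mu_3]$, Silversmith determined the dependence on $\epsilon$ in genus zero, by one argument valid in four chambers, and expected this mirror theorem to hold much more widely. We prove it in every genus, at the level of cycles, for every chamber of every model with nonnegative $R$-charges and proper critical locus. The gauge group is any reductive group, the markings may be broad, and neither a torus action nor a good lift is required. The proof is a one-parameter degeneration of the moduli space, whose special fiber has one piece for each term of the formula.
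\end{abstract}
\maketitle

\section{Introduction}
\subsection{Mirror theorems for the gauged linear sigma model}
The gauged linear sigma model (GLSM) of Fan-Jarvis-Ruan (\cite{FJR}) counts curves in the critical locus $Z(\theta)$ of a function $W$ on a GIT quotient $X(\theta)$. Depending on the chamber containing $\theta$, the result is Gromov-Witten theory, Fan-Jarvis-Ruan-Witten theory, or a mixture of the two. In each chamber there is a further parameter $\epsilon>0$. The theory at $\epsilon=\infty$ is the one of geometric interest, while the theory at $\epsilon=0+$ produces an explicit series, the $I$-function. A \emph{mirror theorem} compares them.

Silversmith (\cite{Sil}) studied a model with gauge group $(\C^*)^4$ whose geometric chamber is the toroidal orbifold $[E^3/\mu_3]$. His main result is a mirror theorem with a single proof for four chambers, which lead from the geometric one to the Landau-Ginzburg one. It concerns genus zero and narrow insertions, and its proof uses a torus action with isolated fixed points. He expected it to extend to many other targets with such actions.

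In this paper we remove these restrictions. Fix any GLSM, in the sense of Definition \ref{def:GLSM}. Let $\sum_\beta q^\beta I_\beta(\hbar)$ be its $I$-function, and put
\[
\mu_\beta(\hbar):=[\hbar I_\beta(\hbar)]_+,\qquad
\mu^{\epsilon}(q,\hbar):=\sum_{0<\beta_\vartheta\le1/\epsilon}q^\beta\mu_\beta(\hbar).
\]
Here $[\,\cdot\,]_+$ discards negative powers of $\hbar$, and $\beta_\vartheta$ is the degree with respect to the polarization. Write $\cF_g^{\epsilon,\theta}$ for the genus $g$ descendant potential and $J^{\epsilon,\theta}$ for the big $J$-function.

\medskip
\noindent\textbf{Theorem \ref{thm:Mirror}.} For every chamber $\theta$ and every $\epsilon$,
\begin{align*}
\cF_g^{\epsilon,\theta}(\bt)&=\cF_g^{\infty,\theta}\big(\bt+\mu^\epsilon(q,-\psi)\big)\qquad\text{for all }g\ge1,\\
J^{\epsilon,\theta}(\bt,q,\hbar)&=J^{\infty,\theta}\big(\bt+\mu^\epsilon(q,-\psi),q,\hbar\big).
\end{align*}
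\medskip

These equalities come from an identity of virtual cycles (Theorem \ref{thm:Cycle}). The insertions are arbitrary cycles in the zero locus of $W$, in narrow or broad sectors. We also do not assume that $\theta$ has a \emph{good lift}, a hypothesis that \cite{FJR} needs for $\epsilon>0$. When there is none we use the stability conditions of Chang-Guo-Li-Li-Zhou (\cite{CGLLZ}). This case already occurs among the chambers that were set aside in \cite{Sil}.

\medskip
\noindent\textbf{Corollary \ref{cor:E3}.} The mirror theorem holds in all genera in \emph{every} GIT chamber of the model for $[E^3/\mu_3]$. In the four chambers of \cite{Sil}, the shift is $I_1^\epsilon-(I_0^\epsilon-1)\psi 1_\theta$, where $I_0^\epsilon1_\theta+I_1^\epsilon/\hbar+\cdots$ is a truncation of the hypergeometric series $I^\theta$ computed there.
\medskip

The idea of the proof is as follows. When $\epsilon$ increases past $1/k$, basepoints of length $k$ are traded for rational tails of degree $k$. The difficulty is that a curve can have many such tails, with no way to tell them apart. We introduce a parameter $\lambda\in\A^1$, and we give each tail, whose node is smoothed by a parameter $t$, a \emph{scale} $v$ satisfying
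\[
tv=\lambda .
\]
A basepoint of length $k$ is allowed only where the scale is nonzero. The resulting family is proper. Its general fiber is the moduli space for $\epsilon=1/k$. The pieces of its special fiber are the moduli spaces on the other side of the wall, with any number of scaled tails attached, and integrating out one scaled tail gives $\mu_\beta(-\psi)$.

The shape of the formula is due to Ciocan-Fontanine and Kim. For quasimaps, that is, without $R$-charge or superpotential, it was proved in genus zero in the presence of a torus action (\cite{CK14,CCK}), in all genera for projective complete intersections (\cite{CK20}), and in general by Zhou (\cite{Zhou22}). Outside of geometric chambers it is known with narrow insertions for Fermat polynomials (\cite{RR} in genus zero, \cite{Zhou20} in all genera), and for hybrid models of complete intersections with gauge group $\C^*$ (\cite{CR} in genus zero, Clader-Janda-Ruan \cite{CJR} in all genera). Shoemaker (\cite{Sho}) obtained genus-zero $I$-functions for abelian models by another method. None of these results covers the mixed chambers of \cite{Sil} in positive genus, or general non-geometric chambers.

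The closest work is \cite{Zhou22}, which handles multiple tails by blowing up the stack of curves (``entangled tails'') and localizing on a master space. Our degeneration replaces both steps, and for $W=0$ and trivial $R$-charge it gives a short proof of Zhou's formula for proper targets. The space in Section \ref{sec:Tails} is essentially his master space for a single tail, and our study of limits over a valuation ring is close to his. Scales are modeled on Woodward's scaled curves (\cite{Woo}). Related constructions are the weighted blowups of \cite{MM} and the graph construction of \cite{CK20}.

Two questions are not addressed here. We do not compare different chambers $\theta$; for all-genus results of that kind on the quintic, see \cite{CCF,GJR}. Nor do we compare our broad invariants, which are defined by cosection localization, with those defined by matrix factorizations in \cite{FK}.

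\medskip
\noindent\textbf{Plan of the paper.} Section \ref{sec:Background} recalls orbifold curves and cosection localization. Sections \ref{sec:Targets}, \ref{sec:Moduli} and \ref{sec:Invariants} define the targets, the moduli stacks and the invariants. In Section \ref{sec:Tails} we study one tail, and in Section \ref{sec:Degeneration} we build the degeneration. The mirror theorems are proved in Section \ref{sec:Mirror} and applied to $[E^3/\mu_3]$ in Section \ref{sec:I}. Section \ref{sec:Notation} lists notation.

\section{Background}\label{sec:Background}
The ground field is $\C$. Chow groups are those of \cite{Kre}, with rational coefficients; they push forward along proper morphisms of Deligne-Mumford type (\cite{BS}, Appendix B). Stacks of curves are tacitly replaced by sufficiently large open substacks of finite type.

\subsection{Orbifold curves and the inertia stack}\label{sec:Curves}
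Let $\fM^{\tw}_{g,m}$ be the smooth stack of balanced twisted curves $\cC$ of genus $g$ with $m$ markings (\cite{AV,Ols}). The markings are gerbes, which we do not trivialize; their union is $\Sigma$. We write $C$ for the coarse curve, and $\wl$ for the log canonical bundle of either $C$ or $\cC$. Tangent lines and $\psi$ classes are always taken on $C$. If $\tau$ smooths a node of $\cC$ of order $r$, then $t=\tau^r$ smooths the node of $C$.

For a smooth Deligne-Mumford stack $X$, the rigidified inertia stack $\IX$ parametrizes representable maps from $\mu_r$-banded gerbes to $X$. We denote the locally constant function $r$ by $\br$. We use two facts from \cite{AGV}, Sections 3.6 and 5. The tangent space of $\IX$ is the space of sections of $TX$ over the gerbe. Cutting a twisted curve at chosen separating nodes is an \'etale morphism on stacks of curves, and maps from the whole curve form the fiber product over $\IX$ of the stacks of maps from the pieces, with the band inverted on one side.

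\subsection{Localized virtual pullbacks}\label{sec:Cosection}
Let $f:M\to N$ be a morphism of Deligne-Mumford type with a perfect obstruction theory, so that the normal cone $\fC_f$ is embedded in a vector bundle stack $\fE_f$. A cosection $\sigma$ of the obstruction sheaf is a linear function on $\fE_f$. Let $M(\sigma)\subseteq M$ be the locus over which it vanishes identically.

For $M$ Deligne-Mumford, Kiem and Li (\cite{KL13}) define a localized Gysin map
\[
0^!_\sigma:A_*(\{\sigma=0\})\to A_*(M(\sigma)).
\]
On cycles lying over $M(\sigma)$ it is the usual Gysin map. For other cycles one blows up, so that $\sigma$ surjects onto $\O(-D)$; one then applies the Gysin map of the kernel, intersects with $-D$, and pushes forward.

\begin{Def}
We call $\sigma$ \emph{admissible} if it vanishes on $\fC_f$. This property is preserved by base change. In this case, specialization to the normal cone followed by $0^!_\sigma$ defines
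\[
f^!_\sigma:A_*(N')\to A_*(M(\sigma)\times_NN')
\]
for each $N'\to N$ such that $M\times_NN'$ is Deligne-Mumford.
\end{Def}

\begin{prop}[\cite{Man}, \cite{KL13}, and \cite{CKL}, Section 2]\label{prop:Pullback}\
\begin{enumerate}
\item $f^!_\sigma$ commutes with proper pushforward, flat pullback, Chern classes, and intersection with Cartier divisors.
\item Let $M\xrightarrow{f}N\xrightarrow{h}S$ carry compatible perfect obstruction theories, where $M$ is Deligne-Mumford and $N$ has affine stabilizers. Let $\sigma$ be admissible for $hf$, and let $\sigma'$ be its pullback to $\fE_f$. Then $\sigma'$ is admissible, and $(hf)^!_\sigma=f^!_{\sigma'}\circ h^!$ as maps to $A_*(M(\sigma'))$.
\end{enumerate}
\end{prop}

As we need (2) in this relative form, we recall the argument. The map $\fE_f\to\fE_{hf}$ sends $\fC_f$ to $\fC_{hf}$, so $\sigma'$ is admissible. Suppose $S$ is integral, and let $\mathcal D\to\A^1$ be the deformation of $S$ to $\fC_h$. In the proof of functoriality in \cite{Man}, the morphism $M\times\A^1\to\mathcal D$ is given a bundle stack with general fiber $\fE_{hf}$ and special fiber $\fE_f\oplus f^*\fE_h$. It maps to $\fE_{hf}$, compatibly with the map of cones induced by $\mathcal D\to S$. So $\sigma$ pulls back to an admissible cosection, equal to $(\sigma',0)$ on the special fiber. By (1) the two fibers give the same class. The general fiber gives $(hf)^!_\sigma[S]$. The special fiber gives $f^!_{\sigma'}h^![S]$, because $[\fC_h]\in A_*(\fE_h)$ is the flat pullback of $h^![S]$.

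\section{The targets $Z(\theta)$}\label{sec:Targets}
A function $f$ \emph{has weight} $\rho$, for a character $\rho$, if $f(\gamma x)=\rho(\gamma)f(x)$.

\begin{Def}\label{def:GLSM}
A \emph{GLSM} consists of a reductive group $\Gamma$, a surjective character $\chi:\Gamma\to\C^*$ with kernel $G$, an affine $\Gamma$-variety $V$ with at worst local complete intersection singularities, a function $W$ on $V$ of weight $\chi$, and a character $\vartheta$ of $\Gamma$. We put $\theta=\vartheta|_G$ and require:
\begin{enumerate}
\item The $G$-semistable locus $V^{ss}(\theta)$ is smooth, nonempty, and equal to $V^s(\theta)$.
\item If a nonzero function on $V$ has weight $\chi^c$, then $c\ge0$.
\item The critical locus $Z=Z(\theta)$ of $W$ on $X=X(\theta):=[V^{ss}(\theta)/G]$ is proper.
\end{enumerate}
\end{Def}

In \cite{FJR}, $V$ is a vector space and $\Gamma=G\cdot\C^*_R$. Condition (2) then holds whenever the $R$-charges are nonnegative. We give $Z$ its reduced structure, and write $\Crit(W)\subseteq V$ for the closure of its preimage in $V^{ss}(\theta)$.

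\begin{notation}\label{not:f}
Replace $\vartheta$ by a positive power, so that the unstable locus is cut out by functions $f_0,\ldots,f_N$ of $G$-weight $\theta$. We may take them to be eigenvectors of $\Gamma$. After multiplying $\vartheta$ by a power of $\chi$, we may assume that
\[
f_j\text{ has weight }\vartheta\chi^{-b_j},\qquad b_j\in\Z_{\ge0}.
\]
We fix these choices. The lift $\vartheta$ is \emph{good} if one can take all $b_j=0$, and in that case we do so.
\end{notation}

The coarse space of $X$ is projective over $\Spec\C[V]^G$, and its open subsets $\{f_j\ne0\}$ are affine. Hence it is \emph{finite} over $\P^N\times\Spec\C[V]^G$.

The group $\Gamma/G=\C^*$ acts on $X$, and $W$ has weight one. Let $\upsilon$ be the involution of $\IX$ that inverts the band and acts by $-1\in\C^*$.

\section{Moduli spaces of LG-quasimaps}\label{sec:Moduli}
\subsection{LG-quasimaps and their linear systems}
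A character $\rho$ of $\Gamma$ gives a line bundle $L_\rho$ on $[V/\Gamma]$.

\begin{Def}
An \emph{LG-quasimap to $X$} is a twisted curve $\cC$, a representable map $u:\cC\to[V/\Gamma]$, and an isomorphism $u^*L_\chi\cong\wl$. The points sent to the unstable locus, called \emph{basepoints}, must be finite in number and distinct from the nodes and markings. It is an \emph{LG-quasimap to $Z$} if $u$ factors through $[\Crit(W)/\Gamma]$. Its \emph{degree} is the homomorphism $\beta:\rho\mapsto\beta_\rho:=\deg u^*L_\rho$. In particular $\beta_\chi=2g-2+m$.
\end{Def}

LG-quasimaps to $X$ form an algebraic stack $\fQ_{g,m}(\beta)$, of Deligne-Mumford type over $\fM^{\tw}_{g,m}$. At each orbifold point some $f_j$ is nonzero, so $u^*L_\vartheta$ descends to a line bundle $L$ on $C$. We get sections
\[
s_j:=u^*f_j\in H^0(C,L\otimes\wl^{-b_j}),
\]
whose common zeroes are the basepoints. We call $(C,L,s)$ the \emph{linear system} of $u$. Linear systems are themselves the LG-quasimaps of a GLSM, with $V=\C^{N+1}$, $\Gamma=(\C^*)^2$, $W=0$ and target $\P^N$.

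\begin{Def}
The \emph{length} at a smooth unmarked point $x$ is
\[
\ell(x):=\min_j(\ord_xs_j-b_j).
\]
For $\epsilon\in\Q_{>0}$, an LG-quasimap is \emph{$\epsilon$-stable} if $\epsilon\ell(x)\le1$ for all $x$ and $\wl\otimes L^\epsilon$ is ample. The symbols $\infty$ and $0+$ stand for sufficiently large and sufficiently small $\epsilon$.
\end{Def}

Stability depends only on the linear system, and a point of positive length is a basepoint. For a good lift this is the stability of \cite{FJR}. In general it is the $\Omega$-stability of \cite{CGLLZ}, for the set $\{f_j\}$ and the parameter $A=1/\epsilon$. If the lift is not good, $\infty$-stable LG-quasimaps may still have basepoints.

\begin{thm}[\cite{FJR,CGLLZ}]\label{thm:DM}
The $\epsilon$-stable LG-quasimaps to $X$ form a Deligne-Mumford stack $\LGQ^\epsilon_{g,m}(X,\beta)$ of finite type. The closed substack $\LGQ^\epsilon_{g,m}(Z,\beta)$ is proper. In particular, the stack of $\epsilon$-stable linear systems of given genus, number of markings and degree is proper.
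\end{thm}

When $V$ is a vector space and the lift is good, only \cite{FJR} and the properness of the usual quasimap spaces of $\P^N$ (\cite{CKM}) are needed.

\begin{observation}\label{obs:Walls}
On each component of $C$ some $s_j$ is nonzero, so $\deg L\ge0$ on components where $\deg\wl\ge0$. Hence $\LGQ^\epsilon_{g,m}(X,\beta)$ is empty unless
\begin{equation}\label{eq:Positive}
\beta_\vartheta\ge0\quad\text{and}\quad 2g-2+m+\epsilon\beta_\vartheta>0 .
\end{equation}
Condition \eqref{eq:Positive} persists when $\epsilon$ increases. Given \eqref{eq:Positive}, stability says that all lengths are at most $\lfloor1/\epsilon\rfloor$, that $\deg L>\lfloor1/\epsilon\rfloor$ on components where $\deg\wl=-1$, and that $\deg L>0$ on components where $\deg\wl=0$. So the moduli space changes only as $\epsilon$ increases past a value $1/k$, with $k\in\Z_{>0}$.
\end{observation}

\subsection{Extending families}
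Throughout, $R$ is a complete discrete valuation ring with algebraically closed residue field, maximal ideal $\mathfrak m$, fraction field $K$ and valuation $\val$. We allow finite extensions of $R$. The next lemma reduces questions of properness to linear systems. It is the standard argument of \cite{AV,CKM,CCK}.

\begin{lem}\label{lem:Lift}
Let $u$ be an LG-quasimap over $K$ whose linear system extends to a linear system $(C,L,s)$ over $R$. Suppose that for each function $h$ of weight $\chi^c$, the section $u^*h$ of $\wl^c$ extends over $C$. Then $u$ extends uniquely to an LG-quasimap over $R$ with linear system $(C,L,s)$. The hypothesis on $h$ always holds for LG-quasimaps to $Z$.
\end{lem}
\begin{proof}
Let $C^\circ\subseteq C$ be the complement of the common zeroes of the $s_j$. It contains the nodes, the markings and the generic points of the special fiber. After trivializing $\wl$ locally on $C^\circ$, we may view $u$ as a map from the generic fiber to $X$. By hypothesis its composition with $X\to\P^N\times\Spec\C[V]^G$ extends. By finiteness, the map to the coarse space of $X$ extends to the normalization of $C^\circ$, and it descends to $C^\circ$ by separatedness.

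Given an extension of the coarse map, \cite{AV}, Section 6, provides after base change a unique twisted structure on the curve and a unique representable extension of the map to $X$. That construction is local on the curve: it uses Abhyankar's lemma at generic points of the special fiber and the purity lemma at closed points. By uniqueness the local extensions glue.

Now $u$ is defined away from finitely many closed points, at which $C$ is a regular surface with no orbifold structure. As $\Gamma$ is reductive, the $\Gamma$-bundle extends uniquely across these points (\cite{CKM}, Section 4.3). As $V$ is affine, the section extends uniquely, and so do the isomorphisms with $\wl$ and $L$.

Finally, $Z$ is proper and reduced, so $h$ is locally constant on it. Its value is zero if $c\neq0$, because the connected components of $Z$ are $\C^*$-invariant. Thus for an LG-quasimap to $Z$, the section $u^*h$ is zero or a complex constant.
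\end{proof}

\section{Evaluation maps, state space, and invariants}\label{sec:Invariants}
\subsection{Evaluation maps and the cosection}
The residue trivializes $\wl$ along each marking, which gives maps $\ev_i:\fQ_{g,m}(\beta)\to\IX$. The residues on the two branches of a node are opposite, so LG-quasimaps glue when their evaluations differ by $\upsilon$. Put
\[
W_m:=W\boxplus\cdots\boxplus W:(\IX)^m\to\A^1,\qquad \cI_m:=W_m^{-1}(0),\qquad\cI:=\cI_1.
\]

Let $\pi$ be the universal curve, and let $\mathbb T$ be the relative tangent complex of $[V/\Gamma]\to B\C^*$. Then $R\pi_*u^*\mathbb T$ is (dual to) a perfect obstruction theory for $\fQ_{g,m}(\beta)$ over $\fM^{\tw}_{g,m}$; see \cite{CKM}, Section 4.5, and \cite{FJR}. Fixing the restriction of $u$ to $\Sigma$ gives the perfect obstruction theory $R\pi_*(u^*\mathbb T(-\Sigma))$ over $\fM^{\tw}_{g,m}\times(\IX)^m$. The derivative $dW:u^*\mathbb T\to\wl$ defines a cosection of the latter,
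\[
\sigma:R^1\pi_*(u^*\mathbb T(-\Sigma))\to R^1\pi_*\omega_{\cC}=\O .
\]

\begin{lem}\label{lem:Admissible}
The map $(\ev_1,\ldots,\ev_m)$ factors through $\cI_m$, and $\sigma$ is admissible for
\[
f:\fQ_{g,m}(\beta)\to\fM^{\tw}_{g,m}\times\cI_m .
\]
It vanishes only at LG-quasimaps to $Z$.
\end{lem}
\begin{proof}
We follow \cite{CL}. Let $\mathbb E$ be the stack of twisted curves with a section of $\wl$. Taking residues gives $\mathbb E\to\fM^{\tw}_{g,m}\times\A^m$, with obstruction theory $R\pi_*\omega_{\cC}$. This map is smooth onto $\fM^{\tw}_{g,m}\times H$, where $H\subseteq\A^m$ is the subspace on which the coordinates sum to zero. For $m>0$, the obstruction space $R^1\pi_*\omega_{\cC}$ is the normal space of $H$.

The morphism $u\mapsto u^*W$ from $\fQ_{g,m}(\beta)$ to $\mathbb E$ lies over $(W,\ldots,W):(\IX)^m\to\A^m$, and it induces $\sigma$ on obstruction sheaves. This proves the first claim. It also shows that on the normal cone over $\fM^{\tw}_{g,m}\times(\IX)^m$, the function $\sigma$ is the normal derivative of $W_m$. The cone $\fC_f$ maps to the cone of the smooth morphism $\mathbb E\to\fM^{\tw}_{g,m}\times H$, so $\sigma$ vanishes on it.

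If $u$ does not map to $Z$, there is a smooth unmarked point $x$, not a basepoint, where $dW\ne0$. On cohomology supported at $x$, the maps $H^1_x(u^*\mathbb T)\to H^1_x(\omega_\cC)\to H^1(\omega_\cC)$ are surjective. Hence $\sigma\ne0$ at $u$.
\end{proof}

\subsection{Virtual class and invariants}
\begin{Def}
Let $Y\to\cI_m$ be a morphism from a separated Deligne-Mumford stack of finite type, and let $\alpha\in A_*(Y)$. The \emph{virtual class with insertion $\alpha$} is
\[
\cV^\epsilon_{g,m,\beta}(\alpha):=f^!_\sigma([\fM^{\tw}_{g,m}]\times\alpha)\in A_*\big(\LGQ^\epsilon_{g,m}(Z,\beta)\times_{\cI_m}Y\big).
\]
We extend it linearly over $\Q[\psi_1,\ldots,\psi_m]$. We write $Y_Z\subseteq Y$ for the preimage of $(\IZ)^m$.

The \emph{state space} is $\cH:=A_*(\cI)$. For $\alpha_i\in\cH[\psi]$, the invariant $\langle\alpha_1,\ldots,\alpha_m\rangle^{\epsilon}_{g,m,\beta}$ is the degree of $\cV^\epsilon_{g,m,\beta}(\alpha_1(\psi_1)\times\cdots\times\alpha_m(\psi_m))$.
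\end{Def}

\begin{rem}
If $Y$ is smooth, $\cV^\epsilon_{g,m,\beta}([Y])$ is the Kiem-Li class of $\LGQ^\epsilon_{g,m}(X,\beta)\times_{\cI_m}Y$. For $Y$ a product of narrow sectors, or of smooth proper substacks of $\cI$, this is the compact type virtual class of \cite{FJR}. Representing broad insertions by cycles on $W^{-1}(0)$ is an idea of \cite{KL20,CKL2}. Since our identities hold over $Y$, they may be capped with any class in $H^*(Y)$, algebraic or not.
\end{rem}

The diagonal $\Delta$ of $\IX$ has normal bundle $T\IX$, with the cosection $dW$. Over $\cI\times\cI$ this cosection is admissible, being the normal derivative of $W\boxplus(-W)$. It vanishes only over the proper stack $\IZ$. We define a pairing on $\cH$ by
\[
(\alpha,\alpha'):=\deg\Delta^!_{dW}(\alpha\times\br^{-1}\upsilon_*\alpha').
\]
On proper sectors it is the Chen-Ruan pairing of $X$.

The following form of Ramond vanishing (compare \cite{PV}) is used only in Section \ref{sec:I}.

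\begin{lem}\label{lem:Ramond}
Let $Y'\to(\IX)^m$ be a morphism and put $Y=\{W_m=0\}\subseteq Y'$. If $\alpha\in A_*(Y)$ is the intersection of a class on $Y'$ with the principal divisor of $W_m$, then $\cV^\epsilon_{g,m,\beta}(\alpha)=0$.
\end{lem}
\begin{proof}
We may assume that $Y'$ is integral, $Y\ne Y'$, and $\alpha=[Y]$. Let $M$ be the fiber product of $\LGQ^\epsilon_{g,m}(X,\beta)$ with $Y'$, or equivalently with $Y$. Let $\fC'$ and $\fC$ be its cones over $\fM^{\tw}_{g,m}\times Y'$ and $\fM^{\tw}_{g,m}\times Y$, inside the bundle stack $\fE$. On the deformation to $\fC'$, with parameter $t$, the function $W_m/t$ is regular. It restricts to $\sigma$ on $\fC'$, by the proof of Lemma \ref{lem:Admissible}. Intersecting the divisors of $t$ and $W_m/t$ in both orders gives $[\fC]=\operatorname{div}(\sigma)\cdot[\fC']$ in $A_*(\{\sigma=0\})$.

In $A_*(\fE)$, the class $[\fC']$ is a combination of classes $[\fE|_S]$ with $S\subseteq M$ integral. If $\sigma|_S=0$ then $\operatorname{div}(\sigma)\cdot[\fE|_S]=0$. Otherwise blow up $S$ as in Section \ref{sec:Cosection}. The divisor of $\sigma$ becomes the sum of the kernel and $\fE|_D$, and $0^!_\sigma$ sends these to $-[D]$ and $[D]$.
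\end{proof}

\section{Equivariant localization on spaces of tails}\label{sec:Tails}
The virtual classes of spaces of tails in this section are the ordinary ones, defined by $R\pi_*u^*\mathbb T$ without a cosection.

\subsection{The $I$-function}
A \emph{tail} is an LG-quasimap to $X$ from an irreducible curve of genus zero with one marking $\star$. Its evaluation lies in $\cI$, by Lemma \ref{lem:Admissible}. Let $\LGQG(\beta)$ be the stack of tails of degree $\beta$ with an isomorphism $(C,\star)\cong(\P^1,\infty)$. Let $\C^*$ act through $\P^1$, with weight $\hbar$ on $T_0\P^1$, and let $F_\beta$ be the fixed locus.

\begin{lem}\label{lem:Bounded}
The tails with a given value of $\beta_\vartheta$ form a stack of finite type. The map $\ev_\star:F_\beta\to\cI$ is proper.
\end{lem}
\begin{proof}
The order $r$ of $\star$ is bounded by the orders of the isotropy groups of $X$. The curve $\cC$ is simply connected, so the $\Gamma$-bundle reduces to the identity component, and then to a maximal torus (\cite{MT}). It is thus given by a cocharacter $\xi$ with denominator $r$, satisfying $\langle\chi,\xi\rangle=-1$ and $\langle\vartheta,\xi\rangle=\beta_\vartheta$.

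Embed $V$ in a representation of $\Gamma$. The generic value of $u$ is a stable point $p$, and $\langle\rho,\xi\rangle\ge0$ for each weight $\rho$ in the support of $p$. For each of the finitely many supports, these conditions on $\xi$ define a rational polyhedron. A nonzero rational vector in its recession cone would give a one-parameter subgroup of $G$, killed by $\theta$, along which $p$ has a limit. This contradicts stability. So there are finitely many $\xi$, and the first claim follows.

On $F_\beta$, each $s_j$ is a multiple of the monomial vanishing only at $0$. Such linear systems form a projective space. If $h$ has weight $\chi^c$, then $u^*h$ is a section of $\O_{\P^1}(-c)$, where $c\ge0$. So it is zero, or it is constant and determined by $\ev_\star$. Now apply Lemma \ref{lem:Lift}.
\end{proof}

\begin{Def}
Write $\widetilde{\ev}_*:=\br\,\upsilon_*(\ev_\star)_*$. We define
\[
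I_\beta(\hbar):=\widetilde{\ev}_*\left(\frac{[F_\beta]^{\vir}}{e_{\C^*}(N^{\vir}_{F_\beta})}\right)\in\cH[\hbar,\hbar^{-1}],\qquad\mu_\beta(\hbar):=[\hbar I_\beta(\hbar)]_+ .
\]
\end{Def}

\subsection{Scaled tails}
Fix an integer $k\ge1$. Put $\epsilon_0=1/k$, and let $\epsilon_+$ be slightly larger than $\epsilon_0$. On a tail with $\beta_\vartheta=k$, all lengths are at most $k$.

\begin{Def}
For $\beta_\vartheta=k$, let $P_\beta$ be the stack of tails of degree $\beta$ together with a \emph{scale} $v\in T_\star^*C$, such that $v\ne0$ if there is a point of length $k$.
\end{Def}

The group $\C^*$ acts on $v$. The quotient $[P_\beta/\C^*]$ parametrizes tails with a line $\mathcal N$ and a map $v:\mathcal N\to T^*_\star C$, subject to the same condition. We put $\hbar=c_1(\mathcal N)$.

\begin{prop}\label{prop:Tail}
The stack $P_\beta$ is Deligne-Mumford and proper over $\cI$, and
\begin{align}
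\widetilde{\ev}_*[P_\beta]^{\vir}_{\C^*}&=\mu_\beta(\hbar),\label{eq:Plus}\\
\Big\langle\frac{\alpha}{\hbar-\psi}\Big\rangle^{\epsilon_+}_{0,1,\beta}&=\big(\alpha,\ \hbar I_\beta(\hbar)-\mu_\beta(\hbar)\big)\qquad\text{for all }\alpha\in\cH.\label{eq:Minus}
\end{align}
\end{prop}
\begin{proof}
First consider linear systems, say over the open subset of $\P^N$ where $s_0(\star)\ne0$. In an affine coordinate $x$ on $C\smallsetminus\star$,
\[
s_j=\sum_{i=0}^{k+b_j}a_{ji}\,x^{k+b_j-i}(dx)^{-b_j}.
\]
By choosing the trivialization of $L$ and the origin of $x$, we arrange $a_{00}=1$ and $a_{01}=0$. The $a_{j0}$ record the value at $\star$. It remains to rescale $x$, which acts with weight $i$ on $a_{ji}$ and with weight $1$ on the coefficient of $v$. A point of length $k$ must be $x=0$, since $a_{01}=0$, and it exists exactly when $a_{ji}=0$ for all $i\ge1$. So scaled linear systems form a bundle of weighted projective stacks over $\P^N$, with homogeneous coordinates $v$ and the remaining $a_{ji}$, $i\geq1$. The first claim follows from Lemma \ref{lem:Lift}, as in the proof of Lemma \ref{lem:Bounded}.

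Next we apply virtual localization (\cite{GP,CKL}). The locus $v=0$ is fixed. It is $\LGQ^{\epsilon_+}_{0,1}(X,\beta)$, whose curves are irreducible by Observation \ref{obs:Walls}, and its normal bundle has Euler class $\psi-\hbar$. Where $v\neq0$, the scale determines the coordinate $x$ up to translation. Thus $\LGQG(\beta)$ is an equivariant $\A^1$-bundle over $\{v\ne0\}$, with fiber weight $\hbar$. It identifies the fixed locus in $\{v\neq0\}$ with $F_\beta$, and the Euler classes of the two virtual normal bundles differ by a factor $\hbar$. Therefore
\[
\widetilde{\ev}_*[P_\beta]^{\vir}_{\C^*}=\hbar I_\beta(\hbar)-\widetilde{\ev}_*\frac{[\LGQ^{\epsilon_+}_{0,1}(X,\beta)]^{\vir}}{\hbar-\psi}.
\]
The left side is a polynomial in $\hbar$, by properness, and the last term contains only negative powers of $\hbar$. This proves \eqref{eq:Plus}.

For \eqref{eq:Minus}, write $Q=\LGQ^{\epsilon_+}_{0,1}(X,\beta)$, and apply Proposition \ref{prop:Pullback}(2) to
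\[
Q\times_{\IX}\cI\to Q\times\cI\to\fM^{\tw}_{0,1}\times\cI .
\]
The first map has obstruction bundle $T\IX$. On it $\sigma$ restricts to $dW$, because the composition $H^0(\wl|_\star)\to H^1(\omega_\cC)=\C$ is the residue. Hence $\langle\alpha\psi^a\rangle^{\epsilon_+}_{0,1,\beta}=(\alpha,\widetilde{\ev}_*(\psi^a\cap[Q]^{\vir}))$, and \eqref{eq:Minus} follows.
\end{proof}

\section{Degenerating the moduli space}\label{sec:Degeneration}
In this section we fix $k\geq1$ and $(g,m,\beta)$ satisfying \eqref{eq:Positive} for $\epsilon_0=1/k$.

\subsection{Curves with scaled tails}\label{sec:Scaled}
Consider twisted curves with a nonnegative integer weight on each component, additive under smoothing of nodes, and of total weight $\beta_\vartheta$. Their stack is \'etale over $\fM^{\tw}_{g,m}$. For a subcurve $C'$ put
\[
\delta(C'):=\operatorname{wt}(C')+k\deg(\wl|_{C'}).
\]
By assumption $\delta(C)>0$. A \emph{critical tail} is a smooth rational unmarked component with one node and weight $k$; it has $\delta=0$. Let $\fM$ be the substack where every other component has $\delta>0$.

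Two critical tails cannot meet, since $\delta(C)>0$. So in $\fM$, a connected subcurve with $\delta=0$ is a single critical tail. It follows that $\fM$ is open. It also follows that the critical tails of a nearby curve are exactly those whose nodes have not been smoothed.

\begin{Def}
Take a smooth chart of $\fM$ at a curve with $e$ critical tails. Let $r_i$ be the orders of their nodes, and let $t_i=\tau_i^{r_i}$ be the smoothing parameters as in Section \ref{sec:Curves}. Over this chart define
\[
\widetilde\fM:=\Spec\O[\lambda,v_1,\ldots,v_e]/(t_1v_1-\lambda,\ldots,t_ev_e-\lambda).
\]
\end{Def}

On overlaps of charts, the $t_i$ are permuted and multiplied by units, and where $t_i$ is invertible the variable $v_i=\lambda/t_i$ may be dropped. Each chart of $\widetilde\fM$ is a complete intersection on which $\lambda$ is a nonzerodivisor, so these identifications are unique and they glue. We obtain a stack $\widetilde\fM$, affine over $\fM$, with a flat map $\lambda:\widetilde\fM\to\A^1$. Each fiber over $\lambda\ne0$ is the open substack of $\fM$ of curves without critical tails.

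To describe the special fiber, consider curves in $\fM$ with $n$ distinct, ordered critical tails $C_1,\ldots,C_n$, attached at points $p_1,\ldots,p_n$ of the remaining curve $C_0$. The smoothing parameter $t_i$ takes values in $T_{p_i}C_0\otimes T_\star C_i$. So along $\tau_i=0$, the coordinate $v_i$ takes values in the dual line. Let $\fN_n$ be the stack of such curves together with elements
\[
v_i\in\operatorname{Hom}(T_{p_i}C_0,T^*_\star C_i),\qquad1\le i\le n .
\]
Setting $\lambda=0$, and $v=0$ on all other critical tails, defines a finite morphism $\nu_n:\fN_n\to\widetilde\fM$.

\begin{lem}\label{lem:Fiber}
The cycle of the special fiber is
\[
\operatorname{div}(\lambda)=\sum_{n\ge0}\frac1{n!}(\nu_n)_*\big(r_1\cdots r_n[\fN_n]\big).
\]
\end{lem}
\begin{proof}
In a chart, the special fiber is smooth over the product of the plane curves $\tau_i^{r_i}v_i=0$. Its cycle is $\prod_i(r_i[\tau_i=0]+[v_i=0])$. The terms of this product are indexed by sets of critical tails, and $\fN_n$ has $n!$ sheets over each term indexed by a set of size $n$.
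\end{proof}

\subsection{The family $\cW$}
We weight the curve of an LG-quasimap by the degrees of $L$.

\begin{Def}\label{def:W}
Let $\cW(X)$ be the stack of LG-quasimaps of degree $\beta$ whose weighted curve lies in $\fM$, together with a lift to $\widetilde\fM$, such that:
\begin{enumerate}
\item every point has length at most $k$, and
\item if $\lambda=0$, every point of length $k$ lies on a critical tail with $v\neq0$.
\end{enumerate}
Let $\cW(Z)$ be the closed substack of LG-quasimaps to $Z$.
\end{Def}

These conditions are open. Indeed, the loci $\{\ell\ge k\}$ and $\{\ell\ge k+1\}$ are closed in the universal curve, because basepoints avoid nodes and markings. Where $\lambda=0$ and $v_i\ne0$ we have $t_i=0$, so the $i$th tail minus its node is open in the universal curve over $\{\lambda=0\}$. Hence the points violating (1) or (2) form a closed subset of the universal curve, and its image is closed.

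The fiber of $\cW(X)$ over any $\lambda\ne0$ is $\LGQ^{\epsilon_0}_{g,m}(X,\beta)$. For the special fiber, put $\cW_n:=\cW(X)\times_{\widetilde\fM}\fN_n$. Given degrees of tails $\beta_1,\ldots,\beta_n$ with $(\beta_i)_\vartheta=k$, put
\[
\mathcal P_{\vec\beta}:=\fM^{\tw}_{g,m+n}\times_{(B\C^*)^n}\prod_{i=1}^n[P_{\beta_i}/\C^*],
\]
where the lines $\mathcal N$ are the tangent lines at the last $n$ markings. By Proposition \ref{prop:Tail}, the maps $\upsilon\circ\ev_\star$ define a proper morphism $\mathcal P_{\vec\beta}\to\fM^{\tw}_{g,m+n}\times\cI^n$.

\begin{lem}\label{lem:Pieces}
Cutting off the $n$ chosen tails gives an isomorphism
\[
\cW_n\cong\coprod_{\beta_0+\beta_1+\cdots+\beta_n=\beta}\LGQ^{\epsilon_+}_{g,m+n}(X,\beta_0)\times_{\fM^{\tw}_{g,m+n}\times(\IX)^n}\mathcal P_{\vec\beta}.
\]
Only finitely many terms, over all $n$, are nonempty.
\end{lem}
\begin{proof}
By Section \ref{sec:Curves}, we need only compare the open conditions. On a chosen tail, Definition \ref{def:W} is the condition defining $P_{\beta_i}$. The critical tails remaining in $C_0$ have $v=0$, so on $C_0$ it says that all lengths are less than $k$. Marking the $p_i$ does not change $\wl|_{C_0}$. Since $\delta(C_0)=\delta(C)>0$, the condition defining $\fM$ is the ampleness of $\wl\otimes L^{\epsilon_+}$ on $C_0$. Finiteness follows from Lemma \ref{lem:Bounded} and $(\beta_0)_\vartheta\ge0$.
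\end{proof}

\subsection{Contraction and properness}
Let $B$ be the proper stack of $\epsilon_0$-stable linear systems of genus $g$ and degree $\beta_\vartheta$ with $m$ markings. We construct a morphism $c:\cW(X)\to B$.

Over the smooth stack of coarse weighted curves, the critical tails form a Cartier divisor $D$ in the universal curve. There is a contraction $\varpi:C\to\overline C$ of these tails: locally, add sections that make all other components stable, and stabilize. The bundle $\O(D)$ has degree $-1$ on each critical tail, and $\wl=\varpi^*\overline\omega_{\log}(D)$. Since $L(kD)$ has degree zero on the critical tails, it equals $\varpi^*\overline L$ for a line bundle $\overline L$. Then
\[
L\otimes\wl^{-b_j}=\varpi^*\big(\overline L\otimes\overline\omega_{\log}^{-b_j}\big)\big(-(k+b_j)D\big),
\]
so $s_j$ determines a section $\overline s_j$ on $\overline C$. Nodes are not basepoints, so each contracted tail becomes a point of length exactly $k$. On the other components $\delta$ is unchanged, hence positive. Thus $(\overline C,\overline L,\overline s)$ is $\epsilon_0$-stable, and this defines $c$.

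On $\cW_n$, the result depends only on the restriction to $C_0$. That is, $c$ factors through a morphism
\[
c_n:\LGQ^{\epsilon_+}_{g,m+n}(X,\beta_0)\to B,
\]
which contracts critical tails and turns the last $n$ markings into basepoints of length $k$.

\begin{prop}\label{prop:Proper}
$\cW(X)$ is a Deligne-Mumford stack of finite type, and $\lambda:\cW(Z)\to\A^1$ is proper.
\end{prop}
\begin{proof}
Over $\lambda\ne0$ this is Theorem \ref{thm:DM}. The special fiber receives a finite surjective morphism from $\coprod_n\cW_n$, which is Deligne-Mumford of finite type by Lemma \ref{lem:Pieces}. This proves the first claim. The preimage of $\cW(Z)$ in $\coprod_n\cW_n$ is proper, by Theorem \ref{thm:DM} and Proposition \ref{prop:Tail}. So the special fiber of $\cW(Z)$ is universally closed, and so is its diagonal. As isomorphism schemes of LG-quasimaps are separated, this fiber is proper.

It remains to check the valuative criterion for an $\epsilon_0$-stable LG-quasimap to $Z$ over $K$ and a nonzero $\lambda\in\mathfrak m$. By Lemma \ref{lem:Lift}, it suffices to show that its linear system has a unique extension satisfying Definition \ref{def:W}.

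Let $(\overline C,\overline L,\overline s)$ be the unique $\epsilon_0$-stable extension. Any extension of the required kind contracts to this one. It has a critical tail over each point of length $k$ in the special fiber of $\overline C$, by Definition \ref{def:W}(2), and over no other point. We may therefore work at one such point.

Choose a formal coordinate $y$ there and trivialize $\overline L$. Write
\[
\overline s_j=\sum_{i\le k+b_j}a_{ji}\,y^{k+b_j-i}(dy)^{-b_j},\qquad a_{ji}\in R,
\]
where $i$ may be negative. As the length is $k$, we have $a_{ji}\in\mathfrak m$ for $i\ge1$, and after renumbering $a_{00}$ is a unit. Moving the origin to $y_0\in\mathfrak m$ replaces $a_{01}$ by
\begin{equation}\label{eq:Center}
a_{01}+(k+b_0)a_{00}\,y_0+O(y_0^2).
\end{equation}
By Hensel's lemma we may assume $a_{01}=0$. Put
\[
\eta:=\min_{j,\ i\ge1}\frac{\val(a_{ji})}{i}\in(0,\infty].
\]

A prestable model with a single rational tail over our point is the blowup of an ideal $(y-y_0,t)$, with $y_0,t\in\mathfrak m$ and $t\ne0$. (To see this, choose two disjoint sections through the tail; their images are $y=y_0$ and $y=y_0+t$.) The node has smoothing parameter $t$, and $x=(y-y_0)/t$ is a coordinate on the tail. The line bundle must be $L=\varpi^*\overline L(-kD)$, which is generated on the tail by $t^k$. Since $dy=t\,dx$, the coefficients of $s_j$ in the coordinate $x$ are $t^{-i}$ times the coefficients of $\overline s_j$ centered at $y_0$.

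By \eqref{eq:Center}, regularity of $s_0$ forces $\val(y_0)\ge\val(t)$. So we may take $y_0=0$ without changing the ideal, and then
\[
s_j=\sum_ia_{ji}t^{-i}\,x^{k+b_j-i}(dx)^{-b_j}.
\]
These sections are regular exactly when $\val(t)\le\eta$. In that case their values at the node are the residue classes of the $a_{j0}$, so the node is not a basepoint. As in the proof of Proposition \ref{prop:Tail}, the tail has a point of length $k$ exactly when $\val(t)<\eta$.

A lift to $\widetilde\fM$ must have $v=\lambda/t$. It exists exactly when $\val(t)\le\val(\lambda)$, and $v$ is nonzero on the special fiber exactly when equality holds. Definition \ref{def:W} is therefore satisfied if and only if
\[
\val(t)=\min\big(\eta,\val(\lambda)\big).
\]
This is a positive rational number. After a finite extension of $R$, it determines one and only one ideal $(y,t)$.
\end{proof}

\section{Mirror theorems}\label{sec:Mirror}
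\subsection{Crossing one value of $\epsilon$}
We keep the notation of Section \ref{sec:Degeneration}. The maps $c$ and $c_n$ induce proper maps from the stacks carrying our virtual classes to $B\times Y_Z$, and we denote these by the same letters.

\begin{prop}\label{prop:OneWall}
For any $Y\to\cI_m$ and $\alpha\in A_*(Y)$, we have in $A_*(B\times Y_Z)$
\[
c_*\cV^{\epsilon_0}_{g,m,\beta}(\alpha)=\sum_{n\ge0}\frac1{n!}\sum_{\substack{\beta_0+\cdots+\beta_n=\beta\\(\beta_i)_\vartheta=k\text{ for }i\ge1}}(c_n)_*\cV^{\epsilon_+}_{g,m+n,\beta_0}\Big(\alpha\times\prod_{i=1}^n\mu_{\beta_i}(-\psi_{m+i})\Big).
\]
\end{prop}
\begin{proof}
The morphism $\tilde f:\cW(X)\to\widetilde\fM\times\cI_m$ is obtained from the morphism $f$ of Lemma \ref{lem:Admissible} by base change and restriction to an open substack. It inherits the obstruction theory and the admissible cosection. Consider
\[
\tilde f^!_\sigma([\widetilde\fM]\times\alpha)\in A_*(\cW(Z)\times_{\cI_m}Y).
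\]
By Proposition \ref{prop:Proper} we can push this class forward to $B\times Y_Z\times\A^1$. There its intersections with $\lambda=1$ and $\lambda=0$ agree. Proposition \ref{prop:Pullback}(1) and Lemma \ref{lem:Fiber} turn this into
\begin{equation}\label{eq:Special}
c_*\cV^{\epsilon_0}_{g,m,\beta}(\alpha)=\sum_{n\ge0}\frac1{n!}\,c_*\Big(r_1\cdots r_n\,\tilde f^!_\sigma([\fN_n]\times\alpha)\Big).
\end{equation}

The term $n=0$ is already in the required form. Fix $n\geq1$ and a term $\cW_{\vec\beta}$ of Lemma \ref{lem:Pieces}. Let $\fN'_n$ be the stack of cut curves $\cC_0,\ldots,\cC_n$ with elements $v_1,\ldots,v_n$, without weights. The morphism $\fN_n\to\fN_n'$ is \'etale, so we may use $\fN_n'$ as the base. Factor the projection as
\[
\cW_{\vec\beta}\times_{\cI_m}Y\xrightarrow{\ f_0\ }\mathcal P_{\vec\beta}\times Y\xrightarrow{\ h\ }\fN_n'\times Y .
\]
The sequence $0\to\O_{\cC_0}(-\sum p_i)\to\O_\cC\to\bigoplus_{i\ge1}\O_{\cC_i}\to0$ gives a compatible triangle of obstruction theories
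\[
R\pi_*\big(u^*\mathbb T|_{\cC_0}(-\Sigma-\textstyle\sum p_i)\big)\to R\pi_*\big(u^*\mathbb T(-\Sigma)\big)\to\bigoplus_{i\ge1}R\pi_*\big(u^*\mathbb T|_{\cC_i}\big).
\]
By Lemma \ref{lem:Pieces}, $f_0$ is a base change of
\[
\LGQ^{\epsilon_+}_{g,m+n}(X,\beta_0)\to\fM^{\tw}_{g,m+n}\times\cI_{m+n},
\]
and the first term of the triangle is the obstruction theory of this morphism. The inclusion $\omega_{\cC_0}\to\omega_\cC$ commutes with trace maps, so $\sigma$ restricts on the first term to the cosection $\sigma_0$ of $\cC_0$. By Proposition \ref{prop:Pullback}(2), the contribution of $\cW_{\vec\beta}$ to $\tilde f^!_\sigma([\fN_n]\times\alpha)$ maps to
\[
(f_0)^!_{\sigma_0}\big([\mathcal P_{\vec\beta}]^{\vir}\times\alpha\big).
\]
Here $[\mathcal P_{\vec\beta}]^{\vir}$ is the flat pullback of $\prod_i[P_{\beta_i}]^{\vir}_{\C^*}$.

This class lives on the locus where $\cC_0$ maps to $Z$ and the tails are arbitrary. That locus is still proper over $B\times Y_Z$, because $\mathcal P_{\vec\beta}$ is proper over $\fM^{\tw}_{g,m+n}\times\cI^n$. We push forward along the latter map first. The $i$th equivariant parameter pulls back to $c_1(T_{p_i}C_0)=-\psi_{m+i}$. So by \eqref{eq:Plus} and flat base change, $r_1\cdots r_n[\mathcal P_{\vec\beta}]^{\vir}$ pushes forward to
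\[
[\fM^{\tw}_{g,m+n}]\times\prod_i\mu_{\beta_i}(-\psi_{m+i}).
\]
Since $(f_0)^!_{\sigma_0}$ commutes with this pushforward, and $c$ factors through $c_n$, equation \eqref{eq:Special} becomes the stated formula.
\end{proof}

\subsection{Crossing all values of $\epsilon$}
Let $\st$ denote the map to $\Mbar_{g,m}\times Y_Z$ that keeps the first $m$ markings and stabilizes the coarse curve. If $2g-2+m\le0$, we take $\Mbar_{g,m}$ to be a point.

\begin{thm}[Mirror theorem for cycles]\label{thm:Cycle}
Fix any GLSM, and suppose $2g-2+m+\epsilon\beta_\vartheta>0$. For any $Y\to\cI_m$ and $\alpha\in A_*(Y)[\psi_1,\ldots,\psi_m]$, we have in $A_*(\Mbar_{g,m}\times Y_Z)$
\[
\st_*\cV^{\epsilon}_{g,m,\beta}(\alpha)=\sum_{n\ge0}\frac1{n!}\sum_{\substack{\beta_0+\cdots+\beta_n=\beta\\0<(\beta_i)_\vartheta\le1/\epsilon\text{ for }i\ge1}}\st_*\cV^{\infty}_{g,m+n,\beta_0}\Big(\alpha\times\prod_{i=1}^n\mu_{\beta_i}(-\psi_{m+i})\Big).
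\]
The sum is finite.
\end{thm}
\begin{proof}
If $\beta_\vartheta<0$, both sides vanish. Otherwise we use induction on $k=\lfloor1/\epsilon\rfloor$. For $k=0$ the claim is Observation \ref{obs:Walls}, and for $k\ge1$ that observation lets us assume $\epsilon=1/k$.

Contracting critical tails changes neither the stabilized curve nor the cotangent lines at the first $m$ markings. So we may multiply Proposition \ref{prop:OneWall} by $\psi$ classes on $B$ and push forward to $\Mbar_{g,m}\times Y_Z$. Each term on the right satisfies
\[
2g-2+(m+n)+(\beta_0)_\vartheta/k=2g-2+m+\beta_\vartheta/k>0 .
\]
The induction hypothesis therefore applies to it at $\epsilon_+$, with $Y\times\cI^n$ in place of $Y$. Note that $(Y\times\cI^n)_Z$ is proper over $Y_Z$.

A term with $n$ tails of degree $k$ and $n'$ tails of smaller degree then has coefficient $1/(n!\,n'!)$. By symmetry in the new markings, this is the same as summing over their $\binom{n+n'}{n}$ shuffles with coefficient $1/(n+n')!$. Finiteness follows from Lemma \ref{lem:Bounded}.
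\end{proof}

\subsection{Generating functions}
For $\bt=\bt(\psi)\in\cH[\psi]$, put
\[
\cF^{\epsilon,\theta}_g(\bt):=\sum_{m,\beta}\frac{q^\beta}{m!}\langle\bt,\ldots,\bt\rangle^\epsilon_{g,m,\beta}.
\]
We regard the $J$-function as a linear functional on $\cH$. Its value on $\alpha$ is
\[
\big(\alpha,J^{\epsilon,\theta}(\bt,q,\hbar)\big):=\Big(\alpha,\ \frac{\bt(-\hbar)}{\hbar}+\sum_{\beta_\vartheta\le1/\epsilon}q^\beta I_\beta(\hbar)\Big)+\sum_{m,\beta}\frac{q^\beta}{m!}\Big\langle\frac{\alpha}{\hbar(\hbar-\psi)},\bt,\ldots,\bt\Big\rangle^\epsilon_{0,1+m,\beta}.
\]
The first summand consists of the unstable terms, as in \cite{CK14,Sil}. Identities between these series are meant for each power $q^\beta$ and each degree in $\bt$. In this sense they also have a meaning at $\epsilon=0+$.

\begin{thm}[All-chamber mirror theorem in every genus]\label{thm:Mirror}
For any GLSM and any $\epsilon\in\Q_{>0}\cup\{0+\}$,
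\begin{align*}
\cF_g^{\epsilon,\theta}(\bt)&=\cF_g^{\infty,\theta}\big(\bt+\mu^\epsilon(q,-\psi)\big)\qquad(g\ge1),\\
J^{\epsilon,\theta}(\bt,q,\hbar)&=J^{\infty,\theta}\big(\bt+\mu^\epsilon(q,-\psi),q,\hbar\big).
\end{align*}
In particular, $\sum_\beta q^\beta I_\beta(\hbar)=J^{\infty,\theta}(\mu^{0+}(q,-\psi),q,\hbar)$.
\end{thm}
\begin{proof}
For $g\ge1$, take degrees in Theorem \ref{thm:Cycle}. Its hypothesis can fail only if $\beta_\vartheta<0$, or if $g=1$ and $m=\beta_\vartheta=0$. In these cases both coefficients vanish.

For the second identity it suffices to show, for each $k\ge1$, that
\[
J^{\epsilon_0,\theta}(\bt,q,\hbar)=J^{\epsilon_+,\theta}\Big(\bt+\sum_{\beta_\vartheta=k}q^\beta\mu_\beta(-\psi),q,\hbar\Big).
\]
Compare the coefficients of $q^\beta$ of degree $m$ in $\bt$. If $k(m-1)+\beta_\vartheta>0$, no unstable terms occur, and the equality follows from Proposition \ref{prop:OneWall} (or is trivial, if $\beta_\vartheta<0$). Suppose $k(m-1)+\beta_\vartheta\le0$. If $\beta_\vartheta<k$, both sides consist of the same unstable term. The only other case is $m=0$ and $\beta_\vartheta=k$, where the equality reads
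\[
(\alpha,I_\beta)=(\alpha,\mu_\beta(\hbar)/\hbar)+\Big\langle\frac{\alpha}{\hbar(\hbar-\psi)}\Big\rangle^{\epsilon_+}_{0,1,\beta}.
\]
This is \eqref{eq:Minus}. For the last statement, set $\epsilon=0+$ and $\bt=0$.
\end{proof}

\section{Calculating the $I$-functions}\label{sec:I}
\subsection{Abelian models}
Suppose that $\Gamma$ is a torus and $V$ is a representation with list of weights $\mathbf R$. Put $D_\rho=c_1(L_\rho)$. The degree $\beta$ of a tail is a rational cocharacter of $\Gamma$, and $e^{2\pi i\beta}\in G$ because $\beta_\chi=-1$. Let $X_\beta$ be the substack of the $e^{-2\pi i\beta}$-twisted sector of $\IX$ on which all coordinates with $\beta_\rho\notin\Z_{\ge0}$ vanish. The following is the calculation of \cite{CCK} and \cite{Sil}, Section 9.

\begin{prop}\label{prop:I}
With $\nu$ running over $\beta_\rho+\Z$,
\[
I_\beta(\hbar)=\prod_{\rho\in\mathbf R}\frac{\prod_{\beta_\rho<\nu<0}(D_\rho+\nu\hbar)}{\prod_{0<\nu\le\beta_\rho}(D_\rho+\nu\hbar)}\cap[X_\beta].
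\]
\end{prop}
\begin{proof}
The degree determines the twisted curve and the bundle, so $\LGQG(\beta)$ is open in $[\bigoplus_\rho H^0(u^*L_\rho)/G]$. Linearize $u^*L_\rho$ with weight zero at $\star$. The weights on $H^0$ are $\nu\hbar$ for $0\le\nu\le\beta_\rho$, and those on $H^1$ are $\nu\hbar$ for $\beta_\rho<\nu<0$. Thus $F_\beta$ is unobstructed, and consists of the sections of weight zero. The map $\upsilon\circ\ev_\star$ makes it a $\mu_{\br}$-gerbe over $X_\beta$, so $\widetilde{\ev}_*[F_\beta]=[X_\beta]$. The nonzero weights give the stated product.
\end{proof}

\subsection{The orbifold $[E^3/\mu_3]$}
The model of \cite{Sil} has $V=\C^{13}$, $G=(\C^*)^4$, $\Gamma=G\times\C^*_R$, and
\[
W=p_x(ax_0^3+x_1^3+x_2^3)+p_y(ay_0^3+y_1^3+y_2^3)+p_z(az_0^3+z_1^3+z_2^3).
\]
We write characters additively, using a basis $\hat t_x,\hat t_y,\hat t_z,\hat t_a$ for those of $G$. The weights of $x_0,x_1,x_2,p_x$ are $\hat t_x-\hat t_a$, $\hat t_x$, $\hat t_x$, $\chi-3\hat t_x$. The same holds for $y$ and $z$, and $a$ has weight $3\hat t_a$.

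A character $\theta=(e_x,e_y,e_z,e_a)$ satisfies Definition \ref{def:GLSM}(1) if it avoids the hyperplanes spanned by weights. These are $e_x=0$, $e_y=0$, $e_z=0$, and $e_a+\sum_{i\in S}e_i=0$ for $S\subseteq\{x,y,z\}$.

The four chambers of \cite{Sil} have $e_a>0$ and admit good lifts. There $x$ is called a \emph{superscript} or \emph{subscript} variable according as $e_x>0$ or $e_x<0$. The state space $\cH(\theta)$ of \cite{Sil} is represented by polynomials in the $D_\rho$ on the narrow sectors of the $\C^*_R$-fixed locus, on which $W$ vanishes. Its unit $1_\theta$ is $I_{\beta^0}$, where $\beta^0$ is the unique degree of a tail with $\beta^0_\vartheta=0$. To match the conventions of \cite{Sil} we apply the substitution $q^\beta\mapsto q^{\beta+\beta_\chi\beta^0}$, which respects products.

\begin{cor}\label{cor:E3}
Theorems \ref{thm:Cycle} and \ref{thm:Mirror} hold in every GIT chamber of this model. Suppose $\theta$ is one of the four characters of \cite{Sil}. Write
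\[
I_0^\epsilon(q)1_\theta+I_1^\epsilon(q)/\hbar+O(\hbar^{-2})
\]
for the part of the series $I^\theta(q,\hbar)$ of \cite{Sil} with $\beta_\vartheta\le1/\epsilon$. Then for all $g\ge1$ and $\bt\in\cH(\theta)[\psi]$,
\[
\cF^{\epsilon,\theta}_g(\bt)=\cF^{\infty,\theta}_g\big(\bt+I_1^\epsilon-(I_0^\epsilon-1)\psi1_\theta\big),
\]
and the same substitution takes $J^{\infty,\theta}$ to $J^{\epsilon,\theta}$.
\end{cor}
\begin{proof}
The $R$-charges are nonnegative, so for the first claim we need only check that $Z(\theta)$ is proper. A nonconstant $G$-invariant monomial is divisible by $p_xx_1$, $p_xx_2$ or $p_xax_0$, or by one of the analogous monomials in $y$ or $z$. All of these vanish on $\Crit(W)$. So $\Crit(W)$ has only constant invariants, and $Z(\theta)$ is proper in every chamber.

Now take one of the four characters. The series of Proposition \ref{prop:I} differs from $I^\theta$ by two kinds of terms, and neither contributes.

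The first kind has $\beta_x\notin\Z$ for a superscript variable $x$. On the corresponding sector $x_1=x_2=0$ and $ax_0\ne0$, so the sector does not meet $\IZ$.

The second kind lies in a sector that fixes a coordinate $x_i$ of a subscript variable. Such a sector pairs to zero with $\cH(\theta)$. For any tail, $\beta_a\ge0$, and $\beta_x\ge0$ or $\beta_x\le-1/3$ according as $x$ is a superscript or subscript variable. Hence on $X_\beta$ we have $p_x=0$ for superscript variables and $x_0=x_1=x_2=0$ for subscript variables. Let $Y'\supseteq X_\beta$ be the locus in the same sector where $x_i$ is also allowed to be nonzero. On $Y'$, the function $W$ is a unit times $x_i^3$, so its divisor is $3[X_\beta]$. By Lemma \ref{lem:Ramond}, every invariant with $\mu_\beta$ as an insertion vanishes.

Finally, $I^\theta$ has no positive powers of $\hbar$, and its constant term is a multiple of $1_\theta$ (\cite{Sil}, Section 7.3). So $\mu^\epsilon(q,\hbar)$ may be replaced by $(I_0^\epsilon-1)\hbar1_\theta+I_1^\epsilon$.
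\end{proof}

The statement about $J$-functions says that $J^{\epsilon,\theta}$ lies on the cone of the $\infty$-stable theory, which is the content of the mirror theorem of \cite{Sil}.

\begin{rem}
Not every chamber of this model has a good lift. Take $\theta=(3,3,3,-12)$. At a point whose nonzero coordinates are $x_0,p_x,y_1,z_1$, the only nonvanishing monomial of weight $n\theta$ is $(x_0^{12}p_x^3y_1^3z_1^3)^n$. At a point whose nonzero coordinates are $x_0,p_x,y_0,z_0$, it is $(x_0^6p_xy_0^3z_0^3)^n$. Their $R$-charges are $3n$ and $n$, so the integers $b_j$ of Notation \ref{not:f} cannot all be equal.
\end{rem}

\section{Notation table}\label{sec:Notation}
\begin{center}
\begin{tabular}{l|l}
Notation&Description\\\hline
$B$&Stack of $\epsilon_0$-stable linear systems\\
$b_j,\ f_j,\ s_j$&$f_j$ has weight $\vartheta\chi^{-b_j}$, and $s_j=u^*f_j$\\
$c,\ c_n$&Contraction morphisms to $B$\\
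$\epsilon_0,\ \epsilon_+$&$1/k$, and a slightly larger number\\
$F_\beta$&$\C^*$-fixed parametrized tails\\
$\cI_m,\ \cI,\ \cH$&Zero locus of $W_m$ in $(\IX)^m$; $\cI_1$; $A_*(\cI)$\\
$\ell(x)$&Length at $x$\\
$\widetilde\fM,\ \fN_n$&Curves with scaled tails; pieces of the special fiber\\
$P_\beta$&Scaled tails of degree $\beta$\\
$\br,\ \upsilon$&Order of the band; gluing involution of $\IX$\\
$\cV^\epsilon_{g,m,\beta}(\alpha)$&Virtual class with insertion $\alpha$\\
$\cW(X),\ \cW(Z)$&Degenerations of the moduli stacks over $\A^1$
\end{tabular}
\end{center}

\end{document}
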